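\documentclass[12pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\Q{\mathbb Q}
\def\T{\mathbb T}
\def\K{\mathbb K}
\def\cS{\mathcal S}
\def\cF{\mathcal F}
\def\cD{\mathcal D}
\def\cH{\mathcal H}
\def\cK{\mathcal K}
\def\cM{\mathcal M}
\def\cP{\mathcal P}
\def\eps{\varepsilon}
\def\lo{\mathrm{low}}
\def\hi{\mathrm{high}}

\title{Growth of Sobolev norms for the\\ cubic--quintic NLS on the circle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the equation $iu_t+u_{xx}=f(|u|^2)u$ on the circle, where $f'(0)\neq0$ and $f''(0)\neq0$. Near zero it is a perturbation of the integrable cubic NLS. For every $s>1$ we construct solutions which start arbitrarily small in $H^s$ and later become arbitrarily large. The growth is due to Arnold diffusion in a finite dimensional model, which is carried by an arithmetically generic set of Fourier modes.
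\end{abstract}

\section{Introduction}

Let $f\in C^\infty(\R,\R)$. The nonlinear Schr\"odinger equation
\begin{equation}\label{nls}
i\partial_tu=-\partial_x^2u+f(|u|^2)u,\qquad x\in\T=\R/2\pi\Z,
\end{equation}
conserves the $L^2$ norm and the Hamiltonian
\[
H=\frac1{2\pi}\int_\T|\partial_xu|^2+F(|u|^2)\,dx,\qquad F'=f,\quad F(0)=0 .
\]
Smooth data which are small in $H^1$ therefore give global smooth solutions, and these stay small in $H^1$. We write $\|u\|_s^2=\sum_k\max(1,|k|)^{2s}|u_k|^2$, where the $u_k$ are the Fourier coefficients of $u$.

When $f$ is affine, \eqref{nls} is the integrable cubic NLS, and its conservation laws make the zero solution Lyapunov stable in $H^s$ for every integer $s\geq1$. For any other $f$ with $f'(0)\neq0$, small solutions obey a nearly integrable system. This is a basic example in the KAM and normal form theory of PDEs, which gives stability for many initial data. Whether \emph{all} small solutions stay small has remained open. We show that they do not, as soon as the quintic term is present.

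\begin{theorem}\label{main}
Assume $f'(0)\neq0$ and $f''(0)\neq0$. Let $s>1$ and $\delta,K>0$. Then \eqref{nls} has a global smooth solution $u$ such that
\[
\|u(0)\|_s\leq\delta\qquad\text{and}\qquad\|u(T)\|_s\geq K
\]
for some $T>0$. One can take $\|u(0)\|_0$ arbitrarily small and $T\leq C\|u(0)\|_0^{-13}$, where $C=C(f,s,\delta,K)$.
\end{theorem}

The theorem covers the nonlinearities $\pm|u|^2u\pm|u|^4u$, with any signs, and the saturable nonlinearities $\pm|u|^2u/(1+|u|^2)$. No potential or external parameter is used.

\subsection{Earlier work}

Polynomial upper bounds for Sobolev norms go back to Bourgain \cite{Bou96} and Staffilani \cite{Sta}. For \eqref{nls} with $f$ analytic and $f'(0)\neq0$, Kuksin and P\"oschel \cite{KP} constructed quasi-periodic solutions, and Bambusi \cite{Bam} proved Nekhoroshev estimates in the energy norm. Bourgain \cite{Bou00} and Bernier, Faou and Gr\'ebert \cite{BFG} showed that most data of size $\eps$ in a high Sobolev norm keep this size for a time $\eps^{-M}$, with $M$ large. These last results exclude data whose actions are in resonance. Our data belong to the excluded set.

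On $\T^2$, growth from arbitrarily small to arbitrarily large norm was proved for the cubic NLS by Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT}, with time estimates by Guardia and Kaloshin \cite{GK}. It was extended to the quintic equation by Haus and Procesi \cite{HP}, and to higher degrees in \cite{GHP}. A recent preprint of Chen \cite{Chen} constructs solutions of the cubic NLS on $\T^2$ whose norm tends to infinity. Quasilinear Schr\"odinger equations are treated in \cite{CGIS}.

On the circle, Gr\'ebert and Thomann \cite{GT} found solutions of the pure quintic NLS which exchange energy among four modes; see also \cite{HT,HP2}. There the cubic term is absent, and the Sobolev norms change by a bounded factor. Chains of invariant tori in the sense of Arnold \cite{Arn} have been used to produce chaotic exchanges of energy in resonant PDEs \cite{GGMP}, and transport in infinite lattices \cite{GG}. To our knowledge, the instability of the zero solution of \eqref{nls} was not known for any $f$ with $f'(0)\neq0$.

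We use several existing techniques. The reduction to a finite set of modes with prescribed resonances is due to \cite{CKSTT}. Unwanted resonances are excluded by a generic choice, adding one family of modes at a time, as in \cite{CKSTT} and, for six-wave resonances, in \cite{HP}. The jump of the actions along a homoclinic loop is computed by the Poincar\'e--Melnikov method \cite{Arn,DLS}. Our shadowing argument is a version of the method of correctly aligned windows \cite{ZG,GL}; we prove it in full.

\subsection{Outline of the mechanism}

The building block is a quadruple of integers $(k,p,q;k')$ with
\[
k+p+q=k',\qquad k^2+p^2+q^2=k'^2 .
\]
It gives a six-wave resonance, in which the modes $k,p,q$ are converted into $k',0,0$. We use a chain of $n$ quadruples $(k_{i-1},p_i,q_i;k_i)$, where $k_0$ and all the $p_i,q_i$ have size $O(N)$, while $k_n\geq\sqrt n\,N$. Moving one unit of action from the beginning of the chain to its end multiplies the square of the $H^s$ norm by a factor of order $n^{s-1}$.

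We add one more quadruple, at low frequency. Its modes have amplitude of order $\eps$, while the chain and the zero mode have amplitude $O(\eps^2)$. The low modes make the zero mode parametrically unstable. The zero mode then behaves like a pendulum, with a saddle at the origin and two homoclinic loops.

While the zero mode rests near the saddle, the chain is frozen. Each excursion along a loop moves a fraction $O(\eps^4)$ of the action of the chain, in a direction determined by the phases at that moment. We select an orbit which makes about $\eps^{-4}$ excursions, all at favourable moments.

\subsection{Comparison with the two-dimensional case}

On $\T^2$ the cubic term moves energy by itself. On the circle its resonant part depends only on the actions. It shifts the frequencies by much more than the strength of the six-wave interactions, so that a direct transfer soon detunes the resonance which causes it. This is why we need many small transfers instead of one heteroclinic connection for each link of the chain.

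The assumption $f''(0)\neq0$ gives both the saddle and its coupling to the chain. Some such assumption is necessary, because of the integrable case. We do not treat non-affine $f$ with $f''(0)=0$, and we do not construct unbounded orbits.

\subsection{Plan of the paper}

In Section \ref{toy} we take a suitable set of modes as given, derive the finite dimensional model, and state the existence of a drifting orbit. The set is constructed in Section \ref{set}, and Theorem \ref{main} is proved in Section \ref{end}. The appendices contain the shadowing argument and the normal form.

\section{The toy model}\label{toy}

After multiplying $u$ by $e^{if(0)t}$ we may assume $f(0)=0$. Put $\sigma=f'(0)$ and $\gamma=f''(0)$. In Fourier variables, \eqref{nls} reads $i\dot u_k=\partial H/\partial\bar u_k$.

A finitely supported integer vector $\nu=(\nu_k)$ is \emph{resonant} if
\[
\sum_k\nu_k=0,\qquad \pi_1(\nu):=\sum_kk\nu_k=0,\qquad\pi_2(\nu):=\sum_kk^2\nu_k=0 .
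\]
For integer vectors, $|\cdot|$ denotes the $\ell^1$ norm. A monomial $a^\alpha\bar a^\beta$ is resonant if $\alpha-\beta$ is. Let $\cP_{2d}$ be the class of real-valued sums, with bounded coefficients, of monomials $a_{k_1}\cdots a_{k_d}\bar a_{l_1}\cdots\bar a_{l_d}$ with $\sum k_i=\sum l_i$. The following Birkhoff normal form is proved in Appendix \ref{bnf}.

\begin{lemma}\label{normal}
Let $r\geq4$. There is a symplectic diffeomorphism $\Phi$ between neighbourhoods of $0$ in $H^1$ which preserves smoothness, satisfies $\|\Phi^{\pm1}(a)\|_{s'}\leq2\|a\|_{s'}$ for $s'\in\{0,1,s\}$, and gives
\[
H\circ\Phi=\sum_kk^2|a_k|^2+\sigma\|a\|_0^4+Z+R,\qquad Z=-\frac\sigma2\sum_k|a_k|^4+\sum_{d=3}^rZ_{2d}.
\]
Here:
\begin{itemize}
\item[(i)] $Z_{2d}\in\cP_{2d}$ has real coefficients and only resonant monomials, and $\|\partial_{\bar a}R\|_1\leq C\|a\|_1^{2r+1}$;
\item[(ii)] the coefficients of a resonant monomial $a_{k_1}a_{k_2}a_{k_3}\bar a_{l_1}\bar a_{l_2}\bar a_{l_3}$ in $Z_6$ and in $\frac\gamma6\cdot\frac1{2\pi}\int|a|^6$ differ by at most
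\[
C/\min\{|k_1-l_i|:\ l_i\neq k_1\}.
\]
\end{itemize}
\end{lemma}

\begin{definition}[Family]
A family is a quadruple $(k,p,q;k')$ with $k+p+q=k'$ and $k^2+p^2+q^2=k'^2$. Its vector is $h=e_k+e_p+e_q-e_{k'}$, so that $h-2e_0$ is resonant.
\end{definition}

\begin{definition}[Chain]
A chain of length $n$ is a set $\cS=\{0\}\cup\cS_\lo\cup\cS_\hi$ of $3n+6$ distinct rational numbers,
\[
\cS_\lo=\{j,p_0,q_0,j'\},\qquad\cS_\hi=\{k_0,\dots,k_n\}\cup\{p_i,q_i:1\leq i\leq n\},
\]
such that $\cF_0=(j,p_0,q_0;j')$ and $\cF_i=(k_{i-1},p_i,q_i;k_i)$, $1\leq i\leq n$, are families. We denote their vectors by $h_0,\dots,h_n$.
\end{definition}

\begin{definition}[Non-degeneracy]\label{nd}
A chain is non-degenerate if every $\nu\in\Z^\cS$ with $|\nu|\leq2r$ has the following properties.
\begin{itemize}
\item[(a)] If $\nu$ is resonant, it is an integer combination of the vectors $h_i-2e_0$.
\item[(b)] If $l,l'\in\Q$ satisfy $l+l'=\pi_1(\nu)$ and $l^2+l'^2=\pi_2(\nu)$, then $l,l'\in\cS$.
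\end{itemize}
\end{definition}

For the rest of this section we fix $n,r\geq4$ and consider a sequence of non-degenerate chains in $\Z$. We assume that $\cS_\lo$ is a fixed rational set multiplied by $j$, and that $\cS_\hi$ is a fixed rational set multiplied by $N=k_0$. The integer $j$ will be fixed large, and $N\to\infty$ along the sequence. We also take positive numbers $\eps=\eps(N)\to0$ and put
\[
\eta=\eps^4 .
\]
Limits and the symbol $o(\cdot)$ refer to $N\to\infty$. Constants are independent of $N$.

\subsection{A path in the space of actions}

Let $\cS^*=\cS\setminus\{0\}$ and $\rho=(9n)^{-s}$. Define $V\in\R^{\cS^*}$ to be $-nh_0$ on $\cS_\lo$. On $\cS_\hi$ put
\[
V_{k_0}=1,\qquad V_{k_1}=2,\qquad V_{k_i}=\rho\ \ (i\geq2),\qquad V_{p_i}=V_{q_i}=v_i,
\]
where
\[
v_1=10n^2,\qquad v_2=8,\qquad v_i=2+i/n\ \ (2<i<n),\qquad v_n=5 .
\]
For a parameter $\mu>0$ and $X\in\R^n$ set
\[
V(X)=\mu V+\sum_{i=1}^nX_i(h_0-h_i),\qquad E_\infty(X)=-\tfrac12V(X)\cdot V(X),
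\]
\[
\omega_i(X)=\partial_{X_i}E_\infty=(h_i-h_0)\cdot V(X).
\]
The variable $X_i$ will measure the action transferred through the family $\cF_i$. The vectors $h_0-h_i$ are linearly independent, so the Hessian of $E_\infty$ is negative definite.

We shall move the same amount of action through $\cF_2,\dots,\cF_n$, and use $\cF_1$ to keep $E_\infty$ constant.

\begin{lemma}\label{path}
There is a smooth function $g_1:[0,1]\to[-\frac12,\frac12]$, independent of $\mu$, with $g_1(0)=0$ and with the following property. On the curve
\[
\Gamma(\varsigma)=\mu\,(g_1(\varsigma),\varsigma,\dots,\varsigma),\qquad0\leq\varsigma\leq1,
\]
the function $E_\infty$ is constant, $V_k(X)>0$ for all $k\in\cS_\hi$, and $\omega_1,\dots,\omega_n$ are positive and pairwise distinct. Moreover $V_{k_n}(\Gamma(1))\geq\mu$.
\end{lemma}

\begin{proof}
By homogeneity take $\mu=1$. Let $X=(X_1,\varsigma,\dots,\varsigma)$ with $|X_1|\leq\frac12$. The components of $V(X)$ at $k_0,k_1,k_n$ are $1-X_1$, $2+X_1-\varsigma$ and $\rho+\varsigma$. At the other $k_i$ they equal $\rho$, and at $p_i,q_i$ they equal $v_i-X_i$. All of these are positive.

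Next, $-h_0\cdot V(X)=4n-4X_1-4(n-1)\varsigma$ lies in $[2,4n+2]$, and
\[
h_i\cdot V(X)=
\begin{cases}
20n^2-1-4X_1+\varsigma\ \geq20n^2-3,&i=1,\\
18-3\varsigma+X_1-\rho\ \in[13,19],&i=2,\\
4+2i/n-2\varsigma\ \in(2,6),&2<i<n,\\
10-3\varsigma\ \in[7,10],&i=n.
\end{cases}
\]
Hence the $\omega_i$ are positive and distinct. Define $g_1$ by $g_1'=-\sum_{i\geq2}\omega_i/\omega_1$ and $g_1(0)=0$. Since $|g_1'|\leq n(4n+21)/(20n^2-3)<\frac12$, the solution exists on $[0,1]$.
\end{proof}

\subsection{Symplectic reduction}

Consider the system $i\dot b=\partial_{\bar b}Z|_\cS$, where $Z|_\cS$ is the restriction of $Z$ to sequences supported in $\cS$.

Let $I^\sharp\in\R^{\cS^*}$ equal $(1,1,1,3)$ on $(j,p_0,q_0,j')$ and vanish on $\cS_\hi$. Then $I^\sharp\cdot h_i=0$ for all $i$. Let $Z_6^{\rm act}(I)$ be the part of $Z_6$ which depends only on the actions $I_k=|b_k|^2$, and put
\[
\lambda_k=\sigma^{-1}\partial_{I_k}Z_6^{\rm act}(I^\sharp),\qquad\lambda_*=\lambda_j+\lambda_{p_0}+\lambda_{q_0}-\lambda_{j'} .
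\]
For $k\notin\cS_\lo$, only the monomials $I_kI_lI_{l'}$ with $l,l'\in\cS_\lo$ contribute to $\lambda_k$. Their coefficients in $\int|a|^6$ do not depend on $k$. By Lemma \ref{normal}(ii), there is a constant $\lambda$, depending only on $f$, such that
\begin{equation}\label{lambda}
\lambda_0=\lambda+O(1/j),\qquad\lambda_k=\lambda+o(1)\quad(k\in\cS_\hi).
\end{equation}

For $k\in\cS^*$ write $b_k=\sqrt{I_k}\,e^{-i\theta_k}$ with $\theta_k\in\R$. We introduce $\zeta\in\mathbb C$, $J=|\zeta|^2$ and $X,\psi\in\R^n$ by
\begin{equation}\label{coord}
\begin{gathered}
b_0=\eps^2\zeta\,e^{-ih_0\cdot\theta/2},\qquad\psi_i=(h_0-h_i)\cdot\theta,\\
I=\eps^2I^\sharp+\eps^4\Big(\frac{\lambda_*-2\lambda}4\,h_0+V(X)-\frac J2\,h_0+I^\perp\Big),
\end{gathered}
\end{equation}
where $I^\perp$ is orthogonal to all the $h_0-h_i$.

By Definition \ref{nd}(a), every monomial $b^\alpha\bar b^\beta$ of $Z|_\cS$ satisfies
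\begin{equation}\label{lattice}
\alpha-\beta=\sum_{i=0}^nm_i(h_i-2e_0),\qquad m_i\in\Z .
\end{equation}
In the new variables it is even in $\zeta$, and it depends on $\theta$ only through the factor $e^{im\cdot\psi}$, where $m=(m_1,\dots,m_n)$. Thus $I^\perp$ is a first integral, and we set it equal to zero. The standard symplectic form then becomes $\eps^4$ times the standard form in $(\zeta,X,\psi)$. In the time $\tau=\sigma\eps^4t$ we obtain the \emph{toy model}
\begin{equation}\label{model}
i\zeta'=\partial_{\bar\zeta}\cH,\qquad X'=-\partial_\psi\cH,\qquad\psi'=\partial_X\cH,
\end{equation}
where $\cH=\sigma^{-1}\eps^{-8}Z|_\cS$ up to an additive constant. We study it for bounded $\zeta$ and for $X$ near $\Gamma$.

\begin{proposition}\label{expansion}
The Hamiltonian is a finite sum
\[
\cH=\sum_m\eta^{|m|}\cH_m(\zeta,X)e^{im\cdot\psi},
\]
where the $\cH_m$ are even in $\zeta$ and bounded with all their derivatives, uniformly in $N$. Along a subsequence, with convergence of all derivatives,
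\begin{align}
\cH_0&\to E_\infty(X)+P_\infty(\zeta,X),&P_\infty&=\Delta(X)J-J^2+g\operatorname{Re}\zeta^2,\label{H0}\\
2\cH_{e_i}&\to A_i(X)\,(c\,\bar\zeta^2+d_i),&A_i&=\prod_{k\in\cF_i}V_k(X)^{1/2}.\label{H1}
\end{align}
Here $\Delta(X)=\frac12h_0\cdot V(X)+\lambda_0-\lambda$. The real constants $g,c,d_i$ are independent of $\mu$ and of the sequence $\eps(N)$, and
\[
g=6\sqrt3\,\gamma/\sigma+O(1/j),\qquad c=6\gamma/\sigma .
\]
\end{proposition}

\begin{proof}
Give weight $1$ to $b_k,\bar b_k$ for $k\in\cS_\lo$, and weight $2$ to the other variables. A monomial of weight $d$ is $\eps^d$ times a smooth function of $(\zeta,X,\psi,\eps^2)$. By \eqref{lattice} all weights are even. The number of monomials and their coefficients are bounded uniformly in $N$.

Suppose that $m\neq0$ in \eqref{lattice}, and let $\bar m=m_1+\dots+m_n$. The modes $p_i,q_i$ with $i\geq1$ contribute degree at least $2|m|$. The modes $k_i$ contribute degree at least
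\[
|m_1|+|m_1-m_2|+\dots+|m_{n-1}-m_n|+|m_n| .
\]
This is at least $2$, and at least $4$ if $\bar m=0$. The modes in $\cS_\lo\cup\{0\}$ contribute weight at least $4|m_0|+4|m_0+\bar m|\geq4|\bar m|$. In all cases the weight is at least $8+4|m|$, which gives the factor $\eta^{|m|}$.

For $m=e_i$, weight $12$ occurs only when $m_0=0$ or $m_0=-1$. The corresponding monomials are
\[
b_{k_{i-1}}b_{p_i}b_{q_i}\bar b_{k_i}\,\bar b_0^2\qquad\text{and}\qquad b_{k_{i-1}}b_{p_i}b_{q_i}\bar b_{k_i}\,\bar b_j\bar b_{p_0}\bar b_{q_0}b_{j'} .
\]
The first occurs $18$ times in the expansion of $|b|^6$, so by Lemma \ref{normal}(ii) its coefficient tends to $3\gamma$. The coefficient of the second is real and bounded, and converges along a subsequence. This proves \eqref{H1}.

Now let $m=0$. Only weights up to $8$ contribute to the limit. The monomial $b_jb_{p_0}b_{q_0}\bar b_{j'}\bar b_0^2$ has coefficient $3\gamma+O(1/j)$. Together with its conjugate it gives $g\operatorname{Re}\zeta^2$. All other monomials of weight at most $8$ depend only on the actions.

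Write $I=\eps^2I^\sharp+\eps^4\tilde I$. Since $I^\sharp\cdot\tilde I$ is constant, the quartic part of $Z$ contributes $-\frac12\tilde I\cdot\tilde I-\frac12J^2$, up to a constant. Again up to constants, $Z_6^{\rm act}$ contributes $\sum_{k\in\cS^*}\lambda_k\tilde I_k+\lambda_0J+o(1)$, and the higher terms contribute $o(1)$. Put $\tilde V=V(X)-\frac J2h_0$. By \eqref{lambda}, \eqref{coord} and $h_0\cdot h_0=4$, the sum of these terms tends to
\[
-\tfrac12\tilde V\cdot\tilde V-\tfrac12J^2+(\lambda_0-\lambda)J=E_\infty(X)+\Delta(X)J-J^2
\]
after a constant is subtracted. This is \eqref{H0}.
\end{proof}

We now fix $j$ so large that $|\lambda_0-\lambda|<|g|/4$, and pass to the subsequence of Proposition \ref{expansion}. Replacing $\zeta$ by $i\zeta$ changes the signs of $g$ and $c$, so we may assume
\[
g>0,\qquad c\neq0 .
\]
For small $\mu$ we have $|\Delta|<g/2$ near $\Gamma$.

\subsection{Averaging and the homoclinic loops}

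By Lemma \ref{path}, $m\cdot\omega\neq0$ near $\Gamma$ whenever $0<|m|\leq2$. We can therefore apply two steps of averaging to $\cH(0,X,\psi)$. The first removes the harmonics $\pm e_i$ at order $\eta$. The terms of order $\eta^2$ then contain only harmonics with $|m|\leq2$, and the second step removes the nonzero ones.

This gives a symplectic map $(X,\psi)=\Psi(y,\varphi)$ which is independent of $\zeta$ and differs from the identity by $O(\eta)$, with all derivatives. It satisfies
\[
\cH(0,\Psi(y,\varphi))=E(y)+O(\eta^3),\qquad X_i=y_i-\eta\,\frac{d_iA_i(y)}{\omega_i(y)}\cos\varphi_i+o(\eta),
\]
where $E\to E_\infty$. We write $\Omega=\nabla E$ and
\[
P(\zeta,y,\varphi)=\cH(\zeta,\Psi(y,\varphi))-\cH(0,\Psi(y,\varphi)).
\]
Then, with all derivatives,
\begin{equation}\label{G}
\cH=G+O(\eta^3),\qquad G=E(y)+P,\qquad P=P_0(\zeta,y)+\eta P_1(\zeta,y,\varphi),
\end{equation}
where $P_0=\cH_0(\zeta,y)-\cH_0(0,y)\to P_\infty$. Since $\partial_{X_i}\Delta=2$,
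\begin{equation}\label{P1}
P_1\to\sum_{i=1}^nA_i(y)\operatorname{Re}\Big[\Big(c\,\bar\zeta^2-\frac{2d_i}{\omega_i(y)}\,J\Big)e^{i\varphi_i}\Big].
\end{equation}
The functions $P_0,P_1$ are even in $\zeta$ and vanish at $\zeta=0$. Hence they are $O(|\zeta|^2)$, and so are their derivatives in $(y,\varphi)$.

For fixed $y$, the Hamiltonian $P_\infty$ has a saddle at $\zeta=0$, with exponents $\pm\sqrt{g^2-\Delta^2}$. Write $\zeta=\sqrt J\,e^{i\vartheta}$. Away from the saddle, the level $P_\infty=0$ is given by $J=\Delta+g\cos2\vartheta$, and on it
\[
\vartheta'=-\partial_JP_\infty=J .
\]
It consists of two homoclinic loops $\pm\zeta_*(\tau)$, which we normalize by $\zeta_*(0)=\sqrt{g+\Delta}$. Along $\zeta_*$, the function $J(\tau)$ is even and decays exponentially. The function $\vartheta(\tau)$ is odd and increases to a limit $\vartheta_\infty\in(0,\pi/2)$. The angles solve $\varphi_i'=\omega_i+2J$, so that
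\begin{equation}\label{angles}
\varphi_i(\tau)=\varphi_i(0)+\omega_i\tau+2\vartheta(\tau).
\end{equation}

Integrating the limit of $-\partial_{\varphi_i}P_1$ along the two halves of this orbit gives
\[
\cK_i^\pm(y,\varphi)=A_i\int_{\pm\tau>0}J\Big(c\sin(\varphi_i+\omega_i\tau)-\frac{2d_i}{\omega_i}\sin(\varphi_i+\omega_i\tau+2\vartheta)\Big)d\tau .
\]
By parity,
\begin{equation}\label{kick}
\cK_i^-+\cK_i^+=\cM_i(y)\sin\varphi_i,
\end{equation}
where
\[
\cM_i=A_i\Big(c\int_\R J\cos(\omega_i\tau)\,d\tau-\frac{2d_i}{\omega_i}\int_\R J\cos(\omega_i\tau+2\vartheta)\,d\tau\Big).
\]

\begin{lemma}\label{melnikov}
If $\mu$ is small enough, then $\cM_i\neq0$ on $\Gamma$ for every $i$.
\end{lemma}

\begin{proof}
As $\mu\to0$ we have $\omega_i\to0$ and $\Delta\to\lambda_0-\lambda$, uniformly on $\Gamma$. Since $J\,d\tau=d\vartheta$, the two integrals tend to $2\vartheta_\infty$ and $\sin2\vartheta_\infty$, evaluated at $\Delta=\lambda_0-\lambda$. Both limits are positive. If $d_i=0$, the claim follows from $c\neq0$. If $d_i\neq0$, the second term dominates.
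\end{proof}

We fix such a $\mu$. We also fix a small open neighbourhood $U$ of $\Gamma$ such that all the above holds near $\overline U$, and put
\[
\cD=\{(\zeta,y,\varphi):\ |\zeta|^2<2g,\ y\in U,\ \varphi\in\R^n\}.
\]

\subsection{Existence of a drifting orbit}

Solutions of \eqref{nls} will satisfy the toy model only up to an error, which depends on the whole infinite dimensional solution. We state the result in a form that allows for this.

\begin{definition}[Approximate flow]\label{flow}
An approximate flow with constant $C_0$ assigns to each $Y_0\in\cD$ a $C^1$ curve $Y(\tau)=(\zeta,y,\varphi)(\tau)$ with $Y(0)=Y_0$. The curve is defined until it reaches $\partial\cD$ or until $\tau=\eta^{-5/2}$. We require that:
\begin{itemize}
\item[(i)] $Y$ solves Hamilton's equations for $G$ with an error at most $C_0\eta^3$;
\item[(ii)] $|G(Y(\tau))-G(Y_0)|\leq C_0\eta^3$;
\item[(iii)] if the curve issued from $Y_0$ lies in $\cD$ on $[0,\tau]$, then so do the curves issued from nearby points, and on this interval they depend continuously on the initial point in the uniform norm.
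\end{itemize}
\end{definition}

\begin{proposition}\label{drift}
Fix $C_0$. For large $N$, every approximate flow with constant $C_0$ has an orbit which stays in $\cD$ up to a time $\tau_*\leq C\eta^{-9/4}$ and satisfies
\[
y(0)=\Gamma(0)+o(1),\qquad y(\tau_*)=\Gamma(1)+o(1).
\]
\end{proposition}

The proof is given in Appendix \ref{shadow}.

\section{Construction of the set $\cS$}\label{set}

Given $k$ and $t\neq0$, put
\begin{equation}\label{param}
p=(t-1)k,\qquad q=(t^{-1}-1)k,\qquad k'=k+p+q .
\end{equation}
Then $pq=-k(p+q)$, so $(k,p,q;k')$ is a family. Start from $j=1$ and $k_0=t_*$, and build each $\cF_i$ by \eqref{param} with a parameter $t_i$. We denote the resulting set, including $0$, by $\cS(t_*,t_0,\dots,t_n)$.

\begin{proposition}\label{exist}
Let $\mathcal U\subset(1,\infty)^{n+1}$ be open and nonempty. There is a rational point $(t_0,\dots,t_n)\in\mathcal U$ such that $\cS(t_*,t_0,\dots,t_n)$ is a non-degenerate chain for infinitely many positive integers $t_*$.
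\end{proposition}

\subsection{The chain with indeterminate parameters}

We first regard the parameters as indeterminates, so that $\cS$ is a subset of the field $\K=\Q(t_*,t_0,\dots,t_n)$. The elements $1,t_*,p_0,q_0,\dots,p_n,q_n$ are linearly independent over $\Q$. The elements of $\cS$ are the sums of certain distinct subsets of them. In particular they are distinct, and for $l,l',k\in\cS$ we have
\begin{equation}\label{cube}
l+l'=2k\quad\Longrightarrow\quad l=l'=k .
\end{equation}

\begin{lemma}\label{formal}
Let $\nu\in\Z^\cS$.
\begin{itemize}
\item[(a)] If $\sum\nu_k=0$ and $\pi_1(\nu)=0$ in $\K$, then $\nu$ is an integer combination of the vectors $h_i-2e_0$.
\item[(b)] If $l,l'\in\K$ satisfy $l+l'=\pi_1(\nu)$ and $l^2+l'^2=\pi_2(\nu)$, then $l,l'\in\cS$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Subtracting multiples of the $h_i-2e_0$, we remove the components of $\nu$ at $k_n,\dots,k_1$ and $j'$. By linear independence, what remains is a multiple of $e_0$. It vanishes because $\sum\nu_k=0$.

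(b) We use the following observation:
\begin{equation}\label{01}
\alpha,\alpha'\in\K,\quad\alpha+\alpha'=\alpha^2+\alpha'^2=d\in\Z\quad\Longrightarrow\quad\alpha,\alpha'\in\{0,1\}.
\end{equation}
Indeed $(\alpha-\alpha')^2=d(2-d)$, and a negative integer is not a square in $\K$. So $d\in\{0,1,2\}$, and \eqref{01} follows.

We prove (b) by induction, adding one family and one indeterminate at a time.

\emph{The set $\{0,1,t_*\}\subset\Q(t_*)$.} Since $(l-l')^2=2\pi_2-\pi_1^2$ is a polynomial of degree at most two, we have $l=\alpha+\beta t_*$ and $l'=\alpha'+\beta't_*$ with rational coefficients. Comparing coefficients and using \eqref{01}, we find $\alpha,\alpha',\beta,\beta'\in\{0,1\}$ and $\alpha\beta+\alpha'\beta'=0$. Hence $l,l'\in\{0,1,t_*\}$.

\emph{Adding a family.} Suppose that (b) holds for $\cS'\subset\K'$. Let $0\neq k\in\cS'$, let $t$ be a new indeterminate, and add the elements $p,q,k'$ of \eqref{param}. Adding a multiple of the new family vector to $\nu$ changes neither $\pi_1$ nor $\pi_2$, so we may assume $\nu_{k'}=0$. Let $\nu'$ be the restriction of $\nu$ to $\cS'$, and let $l,l'\in\K'(t)$ be as in (b).

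Now $(l-l')^2$ is a Laurent polynomial in $t$ with exponents between $-2$ and $2$. So $l$ and $l'$ are Laurent polynomials with exponents between $-1$ and $1$, and we can write
\[
l=l_0+\alpha p+\beta q,\qquad l'=l_0'+\alpha'p+\beta'q
\]
with coefficients in $\K'$. Compare the coefficients of $t^{\pm1}$ in $l+l'=\pi_1(\nu)$, and those of $t^{\pm2}$ in $l^2+l'^2=\pi_2(\nu)$. By \eqref{01} we get $\alpha,\alpha',\beta,\beta'\in\{0,1\}$.

The terms in $p^2$ and $q^2$ now cancel in the second equation. We substitute $pq=-k(p+q)$ and use the linear independence of $1,p,q$ over $\K'$. This gives
\[
l_0+l_0'=\pi_1(\nu'),\qquad l_0^2+l_0'^2=\pi_2(\nu'),
\]
and
\begin{equation}\label{cross}
\alpha l_0+\alpha'l_0'=\beta l_0+\beta'l_0'=(\alpha\beta+\alpha'\beta')k .
\end{equation}
By induction $l_0,l_0'\in\cS'$. By symmetry it is enough to locate $l$.
\begin{itemize}
\item If $\alpha=\beta=0$, then $l=l_0\in\cS'$.
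\item Let $(\alpha,\beta)=(1,0)$. If $\alpha'\beta'=1$, then \eqref{cross} gives $l_0=0$. Otherwise it gives $l_0+\alpha'l_0'=0$, and again $l_0=0$, by \eqref{cube}. Thus $l=p$. In the same way $(\alpha,\beta)=(0,1)$ gives $l=q$.
\item Let $\alpha=\beta=1$. If $\alpha'\beta'=0$, then \eqref{cross} gives $l_0=k$. Otherwise it gives $l_0+l_0'=2k$, and again $l_0=k$, by \eqref{cube}. Thus $l=k'$.\qedhere
\end{itemize}
\end{proof}

\subsection{Specialization of the parameters}

We use Hilbert's irreducibility theorem in the following form \cite[Chapter 9]{Lang}. \emph{Consider finitely many rational functions of $d$ variables over $\Q$, none of which is a square. The points of $\Q^d$ at which all of them take non-square values are dense in $\R^d$. If $d=1$, these points include infinitely many positive integers.}

\begin{proof}[Proof of Proposition \ref{exist}]
Let $\nu$ range over the vectors with $|\nu|\leq2r$, and put $D_\nu=2\pi_2(\nu)-\pi_1(\nu)^2$. Call a rational choice of the parameters \emph{good} if:
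\begin{itemize}
\item the elements of $\cS$ take distinct values;
\item each $\pi_1(\nu)$ which is nonzero in $\K$ takes a nonzero value;
\item each $D_\nu$ which is not a square in $\K$ takes a non-square value.
\end{itemize}

A good choice gives a non-degenerate chain. Property (a) follows from Lemma \ref{formal}(a). In property (b), the value of $D_\nu$ is the square $(l-l')^2$, so $D_\nu$ is a square in $\K$. By Lemma \ref{formal}(b), the elements $\frac12(\pi_1(\nu)\pm\sqrt{D_\nu})$ belong to $\cS$. Their values are $l$ and $l'$.

By Hilbert's theorem there is a good choice with $(t_0,\dots,t_n)\in\mathcal U$. Keep these values and let $t_*$ be an indeterminate again. The conditions above now concern finitely many polynomials in $t_*$. These polynomials are nonzero, respectively not squares, since one good value exists. A second application of Hilbert's theorem gives infinitely many good positive integers $t_*$.
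\end{proof}

\section{Proof of Theorem \ref{main}}\label{end}

Let $s,\delta,K$ be given, and put $\varkappa=\min(1,2-2/s)>0$. Choose $r,n\geq4$ such that
\begin{equation}\label{nr}
\varkappa(2r+1)\geq100,\qquad\delta^2n^{s-1}\geq1280\cdot4^sK^2 .
\end{equation}
We apply Proposition \ref{exist} to the open subset of $(1,\infty)^{n+1}$ defined by
\[
p_1/k_0<(10n^2)^{-1/(2s)},\qquad1<p_i/k_0<2\quad(2\leq i\leq n).
\]
This set is nonempty, because $p_i=(t_i-1)k_{i-1}$ can be prescribed successively.

Non-degeneracy is invariant under dilations. We multiply the chains by an integer $j$ which clears all denominators and is as large as Section \ref{toy} requires. This gives a sequence of chains as in that section, with $N=jt_*$.

Since $|q_i|<p_i$ and $k_i^2=k_{i-1}^2+p_i^2+q_i^2$, we have $k_1^2\leq3N^2$ and $nN^2\leq k_n^2\leq9nN^2$. By the definition of $V$,
\begin{equation}\label{size}
\sum_{k\in\cS_\hi}V_k|k|^{2s}\leq20\cdot4^snN^{2s},\qquad k_n^{2s}\geq n^sN^{2s}.
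\end{equation}
With $\mu$ fixed as in Section \ref{toy}, we define $\eps=\eps(N)$ by
\begin{equation}\label{eps}
20\cdot4^sn\,\mu\,\eps^4N^{2s}=\delta^2/8 .
\end{equation}
Then $\eps\to0$ and $N\leq C\eps^{-2/s}$.

Given $Y_0\in\cD$, define $b(0)$, supported in $\cS$, by $\Psi$ and \eqref{coord} with $I^\perp=0$. The angles $\theta$ are obtained from $\psi$ by a fixed linear right inverse of the map $\theta\mapsto\psi$. Let $u$ solve \eqref{nls} with the smooth datum $u(0)=\Phi(b(0))$. We have
\[
\|u(0)\|_1\leq C(\eps+\eps^2N)\leq C\eps^\varkappa .
\]
By conservation of mass and energy, $u$ is global and $\|u(t)\|_1\leq C\eps^\varkappa$ for all $t$. Put
\[
a(t)=\Phi^{-1}(u(t)),\qquad b_k(t)=a_k(t)\exp\Big(ik^2t+2i\sigma\int_0^t\|a\|_0^2\,dt'\Big).
\]
Resonant monomials are invariant under these rotations. By Lemma \ref{normal} and \eqref{nr},
\begin{equation}\label{beq}
i\dot b=\partial_{\bar b}Z(b)+O_{H^1}(\eps^{100}).
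\end{equation}
Let $Y(\tau)$ be the coordinates $(\zeta,y,\varphi)$ of $(b_k(t))_{k\in\cS}$ at $t=\tau/(\sigma\eps^4)$, with the angles lifted continuously.

\begin{lemma}\label{approx}
For large $N$, the curves $Y$ form an approximate flow, with a constant independent of $N$.
\end{lemma}

\begin{proof}
Let $z$ be the part of $b$ supported outside $\cS$. We classify the monomials of $Z$ by their factors from $z$ and $\bar z$.

By Definition \ref{nd}(b), no monomial has outside part $z_lz_{l'}$ or $\bar z_l\bar z_{l'}$. Taking $l'=0$ in that definition, we see that no monomial has exactly one outside factor. Monomials with no outside factor, or with outside part $z_l\bar z_{l'}$, Poisson commute with $\|z\|_0^2$. All the others have at least three outside factors. Their coefficients are bounded and they have zero momentum, so Young's inequality gives
\[
\Big|\frac d{dt}\|z\|_0^2\Big|\leq C\|z\|_0^2\|z\|_{\ell^1}+C\eps^{100}\|z\|_0 .
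\]
Moreover $\|z\|_{\ell^1}\leq C\|z\|_0^{1/2}\|z\|_1^{1/2}\leq C\|z\|_0^{1/2}$. Since $z(0)=0$, a continuity argument gives
\[
\|z(t)\|_0\leq\eps^{80}\qquad\text{for }|t|\leq\eps^{-15}.
\]
This range includes $0\leq\tau\leq\eta^{-5/2}=\eps^{-10}$.

It follows from \eqref{beq} that $(b_k)_{k\in\cS}$ solves the equations of $Z|_\cS$ with an error $O(\eps^{80})$. While $Y\in\cD$ and $I^\perp$ is small, the change of variables \eqref{coord} and the change of time each multiply this error by at most $C\eps^{-4}$. Hence $dI^\perp/d\tau=O(\eps^{72})$, and $I^\perp=O(\eps^{62})$.

The vector field for $(\zeta,X,\psi)$ depends on $I^\perp$ with bounded derivatives. Indeed, in the proof of Proposition \ref{expansion} the only singular term involving $I^\perp$ is $-\eps^{-2}I^\sharp\cdot\tilde I$, and it is independent of $(\zeta,X,\psi)$. So \eqref{model} holds with an error $O(\eps^{62})$, and $\cH$ varies by $O(\eps^{52})$.

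Together with \eqref{G}, this proves (i) and (ii) of Definition \ref{flow}. Property (iii) follows from the continuity of the flow of \eqref{nls} in $H^1$.
\end{proof}

Now take the orbit given by Proposition \ref{drift}, and let $T=\tau_*/(\sigma\eps^4)$. At $t=0$ we have $X=o(1)$, and the modes in $\cS_\lo\cup\{0\}$ contribute $O(\eps^2)$ to $\|b\|_s^2$. By \eqref{size} and \eqref{eps},
\[
\|u(0)\|_s^2\leq4\|b(0)\|_s^2\leq\delta^2/2+o(1)\leq\delta^2 .
\]
At $t=T$ we have $X=\Gamma(1)+o(1)$, so that $|b_{k_n}(T)|^2\geq\eps^4\mu/2$. By \eqref{nr}--\eqref{eps},
\[
\|u(T)\|_s^2\geq\frac14\|b(T)\|_s^2\geq\frac18\,\mu\,\eps^4n^sN^{2s}=\frac{\delta^2n^{s-1}}{1280\cdot4^s}\geq K^2 .
\]
Also $\|u(0)\|_0\leq C\eps$ and $|T|\leq C\eps^{-13}$. If $\sigma<0$, then $T<0$, and we replace $u(t)$ by the solution $\bar u(-t)$. This proves Theorem \ref{main}. \qed

\appendix

\section{Proof of Proposition \ref{drift}}\label{shadow}

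Let $e=E(\Gamma(0))$. Since $E\to E_\infty$ and $\omega_1>0$, we can adjust the first coordinate of $\Gamma$ to obtain a curve $\Gamma_\eta\subset\{E=e\}$ with $\Gamma_\eta\to\Gamma$ in $C^1$. Put
\[
w=\eta^{-5/4},\qquad\Sigma^\pm=\{\zeta\in\R:\ \pm\zeta\geq\sqrt g/2\},\qquad\kappa=g/4 .
\]
The loop $\pm\zeta_*$ meets $\Sigma^+\cup\Sigma^-$ only at $\tau=0$, where it crosses $\Sigma^\pm$ transversally. The number $w$ will be the approximate time between two excursions. We shall use
\begin{equation}\label{w}
1/w=o(\eta),\qquad\eta^3w=o(\eta),\qquad\eta^3w^2=o(1).
\end{equation}

\subsection{One passage near the saddle}

\begin{lemma}\label{passage}
Consider an orbit of the approximate flow with $G(Y_0)=e$. Suppose that at some time $\tau_0\leq\frac12\eta^{-5/2}$ it satisfies $\zeta\in\Sigma^+$ and $|y-y_*|\leq\eta^{1/2}$, where $y_*\in\Gamma_\eta$. Shift time so that $\tau_0=0$. Let $W$ be the first time in $(0,2w]$ at which $\zeta\in\Sigma^+\cup\Sigma^-$, and let $W=2w$ if there is none.

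Then the orbit stays in $\cD$ on $[0,W]$, its crossings of $\Sigma^\pm$ are transversal, and $W\to\infty$. With $\bar y=y(W/2)$, the following statements hold uniformly.
\begin{itemize}
\item[(i)] On $[0,W]$ we have $|\zeta(\tau)|\leq C(e^{-\kappa\tau}+e^{-\kappa(W-\tau)}+\eta^3)$.
\item[(ii)] $\bar y=y(0)+\eta\,\cK^+(y_*,\varphi(0))+o(\eta)$ and $\varphi(W)=\varphi(0)+W\Omega(\bar y)+O(1)$.
\item[(iii)] If $\zeta(W)\in\Sigma^+$, then $y(W)=\bar y+\eta\,\cK^-(y_*,\varphi(W))+o(\eta)$.
\item[(iv)] Fix $c_1>0$. If $N$ is large and $\pm(e-E(\bar y))\geq c_1\eta$, then $W\leq C\log(1/\eta)$ and $\zeta(W)\in\Sigma^\pm$.
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{G} and Definition \ref{flow},
\begin{equation}\label{slow}
y'=-\eta\,\partial_\varphi P_1+O(\eta^3)=O(\eta|\zeta|^2+\eta^3),\qquad\varphi'=\Omega(y)+O(|\zeta|^2+\eta^3),
\end{equation}
and
\begin{equation}\label{Penergy}
P=e-E(y)+O(\eta^3).
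\end{equation}

(i) We work under the bootstrap assumption $|y-y_*|\leq2\eta^{1/2}$. By \eqref{Penergy} it gives $P_\infty(\zeta,y_*)=o(1)$. In particular $\zeta(0)=\zeta_*(0)+o(1)$. On bounded time intervals, $\zeta$ is then $o(1)$-close to $\zeta_*$, and $\varphi$ is $o(1)$-close to \eqref{angles}. Hence $W\to\infty$.

Let $\zeta_+,\zeta_-$ be real eigencoordinates at the saddle of $P_\infty(\cdot,y_*)$. The exponents are $\pm\Lambda$ with $\Lambda\geq3\kappa$. Put $\varrho=\max(|\zeta_+|,|\zeta_-|)$. In a small fixed box $\varrho\leq r_0$, and for large $N$,
\[
|\zeta_\pm'\mp\Lambda\zeta_\pm|\leq\kappa\varrho+C\eta^3 .
\]
At a fixed time $\tau_a$ the orbit is in the interior of the box. Suppose that it stays in the box on $[\tau_a,\tau_b]$, and let $B$ be the maximum on this interval of
\[
\varrho(\tau)\big/\big(e^{-\kappa(\tau-\tau_a)}+e^{-\kappa(\tau_b-\tau)}+\eta^3\big).
\]
We integrate the equation for $\zeta_-$ forward from $\tau_a$, and the one for $\zeta_+$ backward from $\tau_b$. This gives
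\[
B\leq C+\frac\kappa{\Lambda-\kappa}B\leq C+\frac B2,
\]
so that $B\leq2C$.

If the orbit reaches the boundary of the box, it does so $o(1)$-close to one of the four branches of $\{P_\infty=0\}$. Near the stable branches the vector field points strictly inward, so the branch is an unstable one. The orbit follows it, and crosses $\Sigma^+$ or $\Sigma^-$ transversally after a bounded time.

This gives the bound in (i), on any interval where the bootstrap assumption holds. Hence $\int|\zeta|^2d\tau\leq C$. By \eqref{slow} and \eqref{w} we get $y-y(0)=O(\eta)$, which closes the bootstrap.

(ii) and (iii). Integrate the first equation in \eqref{slow} over $[0,W/2]$ or over $[W/2,W]$. On bounded intervals next to a crossing of $\Sigma^+$, the integrand converges by \eqref{P1} and \eqref{angles}. The rest is controlled by (i) and \eqref{w}. This gives the formulas for $\bar y$ and $y(W)$. We also obtain
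\begin{equation}\label{plateau}
|y(\tau)-\bar y|\leq C\eta\,(e^{-2\kappa\tau}+e^{-2\kappa(W-\tau)})+C\eta^3w .
\end{equation}
The formula for $\varphi(W)$ follows from \eqref{plateau}, the second equation in \eqref{slow}, and \eqref{w}.

(iv) By \eqref{Penergy} and \eqref{plateau}, there is a constant $T_1$ such that $\pm P\geq c_1\eta/2$ on $[T_1,W-T_1]$. Since $|P|\leq C|\zeta|^2$, the bound (i) at $W/2$ gives $W\leq C\log(1/\eta)$. In particular $W$ is a crossing time.

Near the origin, $P\geq0$ on the real axis and $P\leq0$ on the imaginary axis, because $P=P_\infty+o(1)|\zeta|^2$ and $|\Delta|<g/2$. Enlarging $T_1$, we may assume that $\zeta$ stays in this neighbourhood on $[T_1,W-T_1]$.

The point $\zeta(T_1)$ is close to $\zeta_*(T_1)$, so it lies in the open first quadrant. The point $\zeta(W-T_1)$ lies in the open fourth quadrant if $\zeta(W)\in\Sigma^+$, and in the open second quadrant if $\zeta(W)\in\Sigma^-$. When $P>0$ the orbit cannot cross the imaginary axis, so $\zeta(W)\in\Sigma^+$. When $P<0$ it cannot cross the real axis, so $\zeta(W)\in\Sigma^-$.
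\end{proof}

\subsection{A topological lemma}

\begin{lemma}\label{miranda}
Let $Q_0=([-1,1]^n)^M$, with points $\xi=(\xi_1,\dots,\xi_M)$. For $l=1,\dots,M$, let $F_l:Q_{l-1}\to\R^n$ be continuous and put $Q_l=F_l^{-1}(0)$. Assume that
\[
\xi_{l,i}\,F_{l,i}(\xi)>0\qquad\text{whenever }\xi\in Q_{l-1}\text{ and }|\xi_{l,i}|=1 .
\]
Then $Q_M\neq\emptyset$.
\end{lemma}

\begin{proof}
If $Q_{l-1}$ is empty, put $\tilde F_l(\xi)=\xi_l$. Otherwise extend $F_l$ continuously to $Q_0$, and add $L\operatorname{dist}(\xi,Q_{l-1})\,\xi_l$ to obtain $\tilde F_l$. By compactness, for large $L$ the sign condition holds for $\tilde F_l$ on the whole faces $|\xi_{l,i}|=1$. By the Poincar\'e--Miranda theorem, the maps $\tilde F_l$ have a common zero. Since $\tilde F_l=F_l$ on $Q_{l-1}$, this zero belongs successively to $Q_1,\dots,Q_M$.
\end{proof}

\subsection{Following the path}

\emph{Coordinates near the path.} Consider the map
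\[
\chi(y)=\big(E,\ \Omega_2/\Omega_1,\ \dots,\ \Omega_n/\Omega_1\big)(y).
\]
If $D\chi\,v=0$, then $\Omega\cdot v=0$ and $D^2E\,v$ is parallel to $\Omega$. So $v\cdot D^2E\,v=0$, and $v=0$ by concavity. The same holds for the limit $E_\infty$. Thus $D\chi^{-1}$ is bounded, and $\chi$ is uniformly bi-Lipschitz on balls of a fixed radius centred on $\Gamma_\eta$.

\medskip\noindent
\emph{Prescribed phases.} For a small constant $c_0>0$ put
\[
M=\lceil1/(c_0\eta)\rceil,\qquad y_l=\Gamma_\eta(l/M)\quad(0\leq l\leq M).
\]
For $1\leq l\leq M$ and $\xi_l\in[-1,1]^n$, define $\Theta_l\in(-\frac\pi2,\frac\pi2)^n$ by
\begin{equation}\label{theta}
\cM_i(y_l)\sin\Theta_{l,i}=\Big[\frac{y_l-y_{l-1}}\eta+c_0D\chi(y_l)^{-1}\xi_l\Big]_i .
\end{equation}
The right-hand side is $O(c_0)$. By Lemma \ref{melnikov} we can fix $c_0$ so that $\Theta_l$ is well defined and continuous in $\xi_l$. Let $\Theta_{M+1}=0$. Choose vectors $z_l\in\Z^n$, independent of $\xi$, with $2\pi(z_{l+1}-z_l)=w\,\Omega(y_l)+O(1)$, and put $\phi_l=\Theta_l+2\pi z_l$.

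To $\xi\in Q_0$ we associate the orbit with initial point
\[
\varphi=\phi_1,\qquad y=y_0+\eta\,\cK^-(y_0,\phi_1),\qquad\zeta\in\Sigma^+,\qquad G=e .
\]
By the implicit function theorem, the last equation determines $\zeta$ near $\zeta_*(0)$, continuously in $\xi$.

\medskip\noindent
\emph{The induction.} We construct the maps $F_l$ of Lemma \ref{miranda} so that the following property holds.
\begin{itemize}
\item[$(*)_l$] For $\xi\in Q_{l-1}$ the orbit stays in $\cD$ up to a time $\tau_l\leq2(l-1)w$, which is continuous in $\xi$. At that time
\[
\zeta\in\Sigma^+,\qquad\varphi=\phi_l,\qquad y=y_{l-1}+\eta\,\cK^-(y_{l-1},\phi_l)+o(\eta).
\]
\end{itemize}
It holds for $l=1$ with $\tau_1=0$.

Assume $(*)_l$ for some $l\leq M$. Since $\tau_l\leq C\eta^{-9/4}$, Lemma \ref{passage} applies at $\tau_l$ with $y_*=y_l$. By part (ii) of that lemma, \eqref{kick} and \eqref{theta},
\begin{equation}\label{chi}
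\chi(\bar y)=\chi(y_l)+c_0\eta\,\xi_l+o(\eta).
\end{equation}

Put $W^+=W$ if $\zeta(\tau_l+W)\in\Sigma^+$, and $W^+=2w$ otherwise. Both $W$ and $W^+$ are continuous on $Q_{l-1}$. Indeed, a first crossing before time $2w$ is transversal, so it persists on the same section. If $W=2w$, then $W$ is close to $2w$ for nearby parameters, and $W\leq W^+\leq2w$.

The vector
\[
B=\phi_{l+1}-\varphi(\tau_l+W)+W\Omega(\bar y)
\]
is therefore continuous in $\xi$. By Lemma \ref{passage}(ii), $B=w\,\Omega(y_l)+O(1)$. Define
\[
F_{l,1}=W^+\Omega_1(\bar y)-B_1,\qquad F_{l,i}=\frac{\Omega_i(\bar y)}{\Omega_1(\bar y)}-\frac{B_i}{B_1}\quad(2\leq i\leq n).
\]

We check the sign conditions. For $i\geq2$, \eqref{chi} and \eqref{w} give $F_{l,i}=c_0\eta\,\xi_{l,i}+o(\eta)$. For $i=1$, \eqref{chi} gives $e-E(\bar y)=-c_0\eta\,\xi_{l,1}+o(\eta)$, and we use Lemma \ref{passage}(iv). If $\xi_{l,1}=-1$, then $W^+=O(\log(1/\eta))$ and $F_{l,1}<0$. If $\xi_{l,1}=1$, then $W^+=2w$ and $F_{l,1}>0$.

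Now let $\xi\in Q_l$. Then $W^+\Omega(\bar y)=B$, so $W^+=w(1+o(1))<2w$. Hence $W=W^+$, and at the time $\tau_{l+1}=\tau_l+W$ we have $\zeta\in\Sigma^+$ and $\varphi=\phi_{l+1}$.

By Lemma \ref{passage}(i) and \eqref{Penergy}, $E(\bar y)=e+O(\eta^3)$. The other components of $\chi(\bar y)-\chi(y_l)$ are $O(1/w)$, because $F_{l,i}=0$. Therefore
\[
\bar y=y_l+O(1/w)=y_l+o(\eta),
\]
and Lemma \ref{passage}(iii) gives $(*)_{l+1}$. This last estimate uses the formula for $y$ in $(*)_l$ only through the bound $|y(\tau_l)-y_l|\leq\eta^{1/2}$. So the errors do not accumulate, and all estimates are uniform in $l$.

\medskip\noindent
\emph{Conclusion.} By Lemma \ref{miranda} there is a point $\xi\in Q_M$. By $(*)_{M+1}$, its orbit has the required properties with $\tau_*=\tau_{M+1}\leq2Mw\leq C\eta^{-9/4}$. \qed

\section{Proof of Lemma \ref{normal}}\label{bnf}

The construction is the classical resonant Birkhoff normal form; see \cite{KP,Bam,BFG}. We recall it in order to obtain (ii).

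For $\chi\in\cP_{2d}$ and $s'\geq0$, Young's inequality and the embedding $H^1\subset\ell^1$ give
\[
\|\partial_{\bar a}\chi\|_{s'}\leq C_{s'}\|a\|_1^{2d-2}\|a\|_{s'} .
\]
Hence the time-one flow of $\chi$ is a smooth symplectic map near $0$ in $H^1$. By Gronwall's inequality it preserves every $H^{s'}$, and changes the norm by a factor at most $\exp(C_{s'}\|a\|_1^2)$.

The Poisson bracket maps $\cP_{2d}\times\cP_{2d'}$ into $\cP_{2d+2d'-2}$, since the contracted index is determined by the momentum condition. The bracket with $H_2=\sum k^2|a_k|^2$ multiplies a monomial by $\pm i(\sum k_i^2-\sum l_i^2)$. For a non-resonant monomial, this factor has modulus at least $1$.

By Taylor's formula, $H=H_2+H_4+\dots+H_{2r}+R_0$, with $H_{2d}\in\cP_{2d}$ and $\|\partial_{\bar a}R_0\|_1\leq C\|a\|_1^{2r+1}$. For $d=2,\dots,r$ in turn, we choose $\chi_{2d}\in\cP_{2d}$, without resonant monomials, so that $\{H_2,\chi_{2d}\}$ cancels the non-resonant terms of degree $2d$. We then compose with its time-one flow. Let $\Phi$ be the product of these flows.

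Since $\{H_2,\chi_{2d}\}\in\cP_{2d}$, Taylor expansion along each flow produces terms in the classes $\cP$ and a remainder with the same bound as $R_0$. The coefficients of the $\chi_{2d}$ are purely imaginary, so those of the Hamiltonian stay real.

A quartic monomial is resonant only if $\{k_1,k_2\}=\{l_1,l_2\}$. The resonant part of $H_4$ is thus
\[
H_4^{\rm res}=\sigma\|a\|_0^4-\frac\sigma2\sum_k|a_k|^4 .
\]
This proves everything except (ii).

The polynomial $Z_6$ is the resonant part of
\[
H_6+\{H_4^{\rm res},\chi_4\}+\tfrac12\{H_4-H_4^{\rm res},\chi_4\},\qquad H_6=\frac\gamma6\cdot\frac1{2\pi}\int|a|^6 .
\]
The middle term has no resonant monomials. In the last term, a given resonant monomial arises from a bounded number of contractions. Up to a permutation of the $k_i$ and of the $l_i$, each of them contracts $a_{k_1}a_{k_2}\bar a_{l_1}\bar a_l$ with $a_la_{k_3}\bar a_{l_2}\bar a_{l_3}$. It contributes a bounded constant divided by the nonzero integer
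\[
(k_1-l_1)(k_2-l_1)=(l_2-k_3)(l_3-k_3).
\]
Each of $k_1,k_2,k_3$ occurs in one of these nonzero integer factors, in the form $\pm(k_i-l_{i'})$. This gives (ii). \qed

\end{document}
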